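\documentclass[a4paper,leqno,12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{theoremA}{Theorem A}
\newtheorem*{theoremB}{Theorem B}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{construction}[theorem]{Construction}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\sys}{sys}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Real}{Re}
\newcommand{\M}{\mathcal{M}_g}
\newcommand{\Mb}{\overline{\mathcal{M}}_g}
\newcommand{\Sh}{\mathcal{S}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ddb}{\partial\overline{\partial}}

\title{\textsc{Hilbert-Samuel formulae for moduli spaces of curves of large genus}}
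\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\setcounter{tocdepth}{1}
\maketitle

\begin{abstract}
Let $\Mb$ be the moduli stack of stable curves of genus $g$, with Hodge class $\lambda$ and boundary class $\delta$. We determine the large genus asymptotics of the volume function on the plane spanned by $\lambda$ and $\delta$, inside and outside the nef cone. After normalization, the limit is given by the law of the systole of a random hyperbolic surface and by its analytic continuation. We deduce asymptotic equivalents for the canonical volume of the moduli space and for the degree of the Jacobian locus. We also locate the mass of modular forms with prescribed vanishing along the boundary: it is equidistributed over the surfaces whose systole exceeds an explicit threshold.
\end{abstract}

\tableofcontents

\section{Introduction}
Let $g\geq 3$ be an integer and $\Mb$ the moduli stack of complex stable curves of genus $g$. Its dimension is $N=3g-3$. Write $\lambda$ for the Hodge class, $\delta=\delta_0+\delta_1+\ldots$ for the boundary and $\kappa=12\lambda-\delta$ for Mumford's ample class \cite{Mumford}. A section of $a\lambda-b\delta$ is a Teichm\"uller modular form of weight $a$ that vanishes to order $b$ at infinity. The number of such forms is governed by the \textit{volume}
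\[
\vol(D)=\limsup_{k\to\infty}\frac{N!}{k^N}\dim H^0(\Mb,kD).
\]
If $a\geq 11b\geq 0$, then $D=a\lambda-b\delta$ is nef \cite{CH} and the Hilbert-Samuel formula gives $\vol(D)=D^N$. Outside this range, intersection theory no longer computes the volume. The main example is the canonical class. Its volume is positive for $g\geq 22$ \cite{HM,EH,FJP}, but the proofs of this fact do not determine its size.

In this article we compute the volume function in the large genus limit. The answer involves the entire function
\[
\Lambda(t)=\int_0^{2\pi\sqrt t}\frac{\cosh s-1}{s}\,ds=\sum_{j\geq 1}\frac{(4\pi^2t)^j}{2j\,(2j)!}.
\]

\begin{theoremA}
i. For every real number $t$,
\[
\lim_{g\to\infty}\frac{\vol(\kappa-t\delta)}{\kappa^N}=
\begin{cases}e^{-\Lambda(t)}&\text{if }t\geq -1,\\ e^{-\Lambda(-1)}&\text{if }t\leq -1.\end{cases}
\]
ii. If $t>0$, the limit is unchanged when one adds to $\kappa-t\delta$ a combination of the $\delta_i$, $i\geq 1$, whose coefficients are bounded independently of $i$ and $g$.\\
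iii. The polynomials $(\kappa-z\delta)^N/\kappa^N$ converge to $e^{-\Lambda(z)}$, locally uniformly in $z\in\mathbb C$.
\end{theoremA}

In particular, the formula $\vol(D)=D^N$ becomes asymptotically true on every ray $a\lambda-b\delta$ with $a,b>0$, however far from the nef cone. The denominator is well understood. One has $\kappa^N=N!\,V_g/(2\pi^2)^N$, where $V_g$ is the Weil-Petersson volume, whose asymptotic behavior (\ref{eq:MZ}) was found by Mirzakhani and Zograf.

Two values of $t$ concern classical invariants. The first is the volume $\vol(K_g)$ of the canonical class of a smooth projective model of the coarse moduli space, that is, the leading coefficient of its plurigenera. The second is $\lambda^N$, which is, up to normalization, the degree of the Jacobian locus in the Satake compactification of the moduli of abelian varieties.

\begin{theoremB}
As $g\to\infty$,
\[
\vol(K_g)\sim c_K\Big(\frac{13}{24\pi^2}\Big)^{N}N!\,V_g,\qquad
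\lambda^N\sim c_J\Big(\frac{1}{24\pi^2}\Big)^{N}N!\,V_g,
\]
where
\[
c_K=e^{-\Lambda(11/13)}\approx 1.9\cdot 10^{-15},\qquad
c_J=\exp\int_0^{2\pi}\frac{1-\cos s}{s}\,ds\approx 11.4.
\]
\end{theoremB}

By a theorem of Mirzakhani and Petri \cite{MP}, for $t>0$ the number $e^{-\Lambda(t)}$ is the limiting probability that a random hyperbolic surface has systole at least $2\pi\sqrt t$. This agreement holds at the level of densities. We show that the mass of an orthonormal basis of $H^0(\Mb,k(\kappa-t\delta))$ spreads evenly over those surfaces, when first $k$ and then $g$ tend to infinity (Theorem \ref{thm:mass}). For the canonical class $13\lambda-2\delta$ of the stack, the threshold is $2\pi\sqrt{11/13}\approx 5.78$.

To prove Theorem A we endow $\kappa-t\delta$ with an explicit metric. Its Chern form is a multiple of the Weil-Petersson form, corrected by the complex Hessian of a sum $\sum_\gamma F(\ell_\gamma)$ over short geodesics. The function $F$ is chosen so that an isolated short geodesic creates an almost null direction. We bound the trace norm of the correction by the number of short geodesics (Theorem \ref{thm:trace}), and we bound all the exponential moments of this number uniformly in $g$ (Proposition \ref{prop:moments}). The top power of the Chern form is then negligible on the thin part (Theorem \ref{thm:deg}). Consequently the upper and lower bounds in Demailly's holomorphic Morse inequalities \cite{Demailly} have the same limit.

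Let us situate these results among earlier work. For Siegel modular forms, dimension counts with prescribed vanishing at the boundary go back to Tai \cite{Tai}. They rest on Hirzebruch-Mumford proportionality, which is not available for curves. Faber \cite{Faber} computed $\lambda^N$ in low genus, and Grushevsky \cite{Grushevsky} studied the degree of the Jacobian locus and bounded it from above. Outside the nef cone, the literature concentrates on whether a given class is effective: see Harris-Morrison \cite{HMo} and the survey \cite{CFM}. Theorem A implies that $a\lambda-b\delta$ is big for fixed $a,b>0$ and large $g$, but our object is the value of the volume. The relation $t=L^2/4\pi^2$ between vanishing orders and lengths is the one found in Mirzakhani's use of symplectic reduction \cite{Mir:JAMS}. Finally, the concentration of sections away from a divisor along which they vanish to high order is a known phenomenon, described by Ross and Singer \cite{RS} in the presence of a holomorphic circle action.

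The article is organized as follows. Section \ref{sec:conv} sets the normalizations and states the results that we quote. Section \ref{sec:hess} contains the estimates for a single surface, and Section \ref{sec:short} the probabilistic ones. The metric is constructed and studied in Section \ref{sec:deg}. Theorems A and B are proven in Section \ref{sec:HS}, and the equidistribution theorem in Section \ref{sec:mass}. An appendix adapts the Morse inequalities to our metrics, which are not smooth along the boundary.

\section{Conventions and notations}\label{sec:conv}

\paragraph{Surfaces and constants.} A point of $\M$ is viewed as a hyperbolic surface $X=\Gamma\backslash\HH$, with area element $dA$. Given $R\geq 1$, we let $\Sh$ be the set of unoriented simple closed geodesics of $X$ of length at most $R$, and $n_R$ its cardinality. The letter $C$ stands for positive constants that may depend on $R$, and later on $t$ and $t'$, but never on $g$ or $X$.

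\paragraph{The Weil-Petersson form.} Tangent vectors to Teichm\"uller space are harmonic Beltrami differentials $\mu$, with $\|\mu\|^2=\int_X|\mu|^2dA$. If $s_1,\ldots,s_N$ are the coordinates in an orthonormal basis, we put $\omega=i\sum ds_j\wedge d\overline s_j$. This is the normalization in which $\omega=\sum d\ell\wedge d\tau$ in Fenchel-Nielsen coordinates \cite{Wolpert:book}. A real form $\theta=i\sum\theta_{jk}ds_j\wedge d\overline s_k$ is identified with the hermitian form $\sum\theta_{jk}s_j\overline s_k$. Its eigenvalues, trace and trace norm $\|\theta\|_1$ are those of the matrix $(\theta_{jk})$, and $\theta^N=(\det\theta)\,\omega^N$.

The line bundle $\kappa$ has a hermitian metric $|\cdot|$ which is continuous on $\Mb$ and smooth on $\M$, with first Chern form $\omega/2\pi^2$. See Wolpert \cite{Wolpert:positive,Wolpert:hyperbolic} and Freixas i Montplet \cite[Sec. 4]{Freixas}.

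\paragraph{The boundary.} Around a stable curve with $p$ nodes, $\delta$ has local equation $q_1\cdots q_p=0$, where $q_j$ smooths the $j$-th node. On a small neighborhood, the lengths of the vanishing cycles satisfy
\begin{equation}\label{eq:pinch}
2\pi^2/\ell_j=-\log|q_j|+O(1),
\end{equation}
and the lengths of the other simple closed geodesics are bounded below \cite{Wolpert:hyperbolic,Wolpert:book}. We write $\delta'=\delta-\delta_0$ for the divisor of separating nodes. For the elementary properties of volumes we refer to \cite[Sec. 2.2]{Lazarsfeld}.

\paragraph{Annular covers.} Let $\gamma$ be a simple closed geodesic of length $\ell=\ell_\gamma$. The corresponding cover of $X$ is
\[
A_\gamma=\{z=x+iy\mid 0<y<\pi\}/\ell\mathbb Z,\qquad dA=\frac{dx\,dy}{\sin^2y}.
\]
The distance $d$ to the core is given by $\cosh d=1/\sin y$. We put $w=\ell\cosh d$, the length of the circle through $z$ parallel to the core. A Beltrami differential on $X$ lifts to $\mu(z)\,d\overline z/dz$, and $\mu^0(y)$ denotes the mean of $\mu(z)$ over $x$. If $\mu$ is harmonic, then $\mu=\overline\phi\sin^2y$ with $\phi$ holomorphic on $A_\gamma$.

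\paragraph{Random surfaces.} We let $\PP$ be the probability measure on $\M$ proportional to $\omega^N$, and $\EE$ its expectation. We write $V_{h,n}(b_1,\ldots,b_n)$ for the Weil-Petersson volume of the moduli of surfaces of genus $h$ with geodesic boundaries of lengths $b_j$. Its value at $0$ is $V_{h,n}$, and $V_g=V_{g,0}$. Four results will be used.

(a) \textit{Integration formula} \cite{Mir:simple}. Fix a mapping class group orbit of ordered $k$-tuples of disjoint, pairwise non-isotopic essential simple curves, with complementary pieces of types $(h_i,n_i)$. The expected number of tuples in the orbit with all lengths at most $R$ is bounded by
\[
\frac{C^k}{V_g}\int_{[0,R]^k}\prod_iV_{h_i,n_i}(\ell)\;\ell_1\cdots\ell_k\,d\ell_1\cdots d\ell_k,
\]
each volume being evaluated at the lengths of the boundary of the piece.

(b) \textit{Volume estimates}. By \cite[Sec. 3]{Mir:growth}, $V_{h,n}(b)\leq e^{\sum b_j/2}V_{h,n}$, and $V_{h,n}\leq V_{h+1,n-2}$ for $n\geq 4$. By \cite{MZ}, there is a constant $c>0$ such that, for fixed $n$ and $h\to\infty$,
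\begin{equation}\label{eq:MZ}
V_{h,n}\sim c\,(2h-3+n)!\,(4\pi^2)^{2h-3+n}/\sqrt h.
\end{equation}

(c) \textit{The systole} \cite{MP}. For every $L>0$,
\[
\lim_{g\to\infty}\PP(\sys\geq L)=\exp\Big(-\int_0^L\frac{\cosh s-1}{s}\,ds\Big).
\]

(d) \textit{Absence of tangles} \cite{MT}. Fix $r>0$. With probability tending to $1$ as $g\to\infty$, any two elements of $\Gamma$ that move a common point of $\HH$ by at most $r$ commute.

\section{Complex Hessians of geodesic lengths}\label{sec:hess}
To a simple closed geodesic $\gamma$ we attach the linear form and the hermitian form
\[
\varepsilon_\gamma=\sqrt{2\pi/\ell_\gamma}\;\partial\ell_\gamma,\qquad
B_\gamma=\ddb\ell_\gamma-\frac{2}{\ell_\gamma}|\partial\ell_\gamma|^2.
\]
The main result of this section is uniform up to the boundary of moduli space.

\begin{theorem}\label{thm:trace}
The forms $B_\gamma$ are semipositive, and
\[
\sum_{\gamma\in\Sh}\big(\|\varepsilon_\gamma\|^2+\ell_\gamma^{-2}\tr B_\gamma\big)\leq Cn_R.
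\]
\end{theorem}

\subsection{The second variation}
The first formula below is due to Gardiner \cite{Gardiner}, and the positivity of $B_\gamma$ to Wolpert \cite{Wolpert:length}. We derive them from Dirichlet's principle, which also gives the upper bound that we need.

\begin{proposition}\label{prop:second}
For every tangent vector $\mu$,
\[
\partial\ell_\gamma(\mu)=\frac1\pi\int_{A_\gamma}\mu\,dx\,dy,\qquad
0\leq B_\gamma(\mu)\leq\frac2\pi\int_{A_\gamma}|\mu-\mu^0|^2dx\,dy.
\]
\end{proposition}
\begin{proof}
In this proof, integrals and norms $\|\cdot\|_0$ are taken on $A_\gamma$ with respect to $dx\,dy$. For small $s\in\mathbb C$, put $\nu=s\mu$ and let $\ell(s)$ be the length of $\gamma$ for the conformal structure $|dz+\nu\,d\overline z|$. These structures form a holomorphic disc in Teichm\"uller space. The deformed annular cover has modulus $\pi/\ell(s)$. Hence $\pi\ell(s)$ is the minimum of the Dirichlet integral
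\[
\int\frac{(1+|\nu|^2)|\nabla u|^2-8\Real(\nu u_z^2)}{1-|\nu|^2}
\]
over $u=y+v$, with $v$ real in the Sobolev space $H^1_0(A_\gamma)$. By coercivity, the minimizer satisfies $\|\nabla v\|_0=O(|s|)$. For such $v$, since $u_z=-i/2+v_z$ and $\int v_y=0$, the integral equals
\[
\pi\ell+2\Real\int\nu+2\|\nu\|_0^2+4\|v_{\overline z}\|_0^2+8\Real\int i\nu\,\overline{v_{\overline z}}+O(|s|^3).
\]
Let $E\subset L^2$ be the closed real subspace formed by the $v_{\overline z}$, and $\Pi$ the real orthogonal projection onto $E$. Minimizing, we get
\[
\pi\ell(s)=\pi\ell+2\Real\int\nu+2\|\nu\|_0^2-4\|\Pi(i\nu)\|_0^2+O(|s|^3).
\]
This gives $\partial\ell$. By Stokes' theorem, $E$ and $iE$ are orthogonal for the real scalar product. If $P$ is the projection onto the orthogonal complement of $E\oplus iE$, it follows that
\[
\pi\,\ddb\ell(\mu)=2\|\mu\|_0^2-2\|\Pi(i\mu)\|_0^2-2\|\Pi\mu\|_0^2=2\|P\mu\|_0^2.
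\]
Let $m=\partial\ell(\mu)/\ell$ be the mean of $\mu$. Constants are fixed by $P$. Moreover $\mu^0-m$ is the $\overline z$-derivative of a function of $y$ vanishing at $0$ and $\pi$, so it is killed by $P$. Thus $P\mu=m+P(\mu-\mu^0)$, and the two terms are orthogonal. As $\frac2\pi\|m\|_0^2=2|\partial\ell(\mu)|^2/\ell$, we obtain $B_\gamma(\mu)=\frac2\pi\|P(\mu-\mu^0)\|_0^2$.
\end{proof}

We rewrite the first formula as
\begin{equation}\label{eq:eps}
\varepsilon_\gamma(\mu)=\int_{A_\gamma}\mu\,e\,dA,\qquad e=\sqrt{\frac{2}{\pi\ell}}\,\sin^2y,\qquad\int_{A_\gamma}e^2dA=1.
\end{equation}

\begin{corollary}\label{cor:second}
If $\gamma\in\Sh$ and $\mu$ is harmonic, then $|\varepsilon_\gamma(\mu)|\leq C\|\mu\|$ and
\[
\ell_\gamma^{-2}B_\gamma(\mu)\leq C\int_{A_\gamma\cap\{w\geq 1\}}w^{-2}|\mu|^2dA.
\]
\end{corollary}
\begin{proof}
Write $\mu=\overline\phi\sin^2y$ and $\phi=\sum a_ne^{2\pi inz/\ell}$. Then $\mu^0=\varepsilon_\gamma(\mu)\,e$. By the collar lemma \cite[Ch. 4]{Buser}, a neighborhood of the core whose width depends only on $R$ embeds in $X$. On it, the integral of $e^2dA$ is at least $1/C$, and that of $|\mu^0|^2dA$ is at most $\|\mu\|^2$. This proves the first bound.

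Next, Parseval's identity gives
\[
\int_{A_\gamma}|\mu-\mu^0|^2dx\,dy=\ell\sum_{n\neq 0}|a_n|^2\int_0^\pi e^{-4\pi ny/\ell}\sin^4y\,dy.
\]
We claim that restricting each integral to $\{\sin y\leq\ell\}$ loses at most a constant factor. We may assume $\ell<1$ and, by symmetry, $n>0$. Put $k=4\pi n/\ell$. The whole integral is at most $24k^{-5}$, and the interval $[0,1/k]\subset[0,\ell]$ contributes at least $k^{-5}/C$. This proves the claim. It remains to apply Proposition \ref{prop:second} and to note that $w=\ell/\sin y$ and $dx\,dy=\ell^2w^{-2}dA$.
\end{proof}

\subsection{Traces}
An \textit{axis} will mean a lift $a\subset\HH$ of a member of $\Sh$. We let $h_a$ be a generator of its stabilizer and $\ell_a$ the translation length of $h_a$. We put $w_a(z)=\ell_a\cosh d(z,a)$ and $T_a=\{w_a=\max(1,\ell_a)\}$. Choose $\epsilon=\epsilon(R)>0$ with
\[
\sinh(\epsilon/2)=\min\big(1/2,\,1/\sinh(R/2)\big).
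\]
A point of $\HH$ is \textit{thick} if every non-trivial element of $\Gamma$ moves it by at least $\epsilon$. By comparison of areas, the orbit of a thick point has at most $Ce^r$ points in any ball of radius $r$.

\begin{lemma}\label{lem:count}
i. Choose a point $p_a\in T_a$ for every axis $a$. These points are thick, and for all $z\in\HH$ and $r\geq 0$,
\[
\sum_{d(z,p_a)\geq r}e^{-2d(z,p_a)}\leq Ce^{-r}.
\]
ii. A member of $\Sh$ meets at most $C$ other members. In particular $\Sh$ contains at least $n_R/C$ disjoint geodesics, and $n_R\leq Cg$.
\end{lemma}
\begin{proof}
If $h,h'\in\Gamma$ do not commute, then \cite[Th. 8.3.1]{Beardon}
\begin{equation}\label{eq:beardon}
\sinh\tfrac12d(z,hz)\,\sinh\tfrac12d(z,h'z)\geq 1\quad\text{for all }z\in\HH.
\end{equation}
\textit{i}. For $n\neq 0$ we have $\sinh\frac12d(p_a,h_a^np_a)=\sinh(|n|\ell_a/2)\cosh d(p_a,a)\geq 1/2$. We also have $d(p_a,h_ap_a)\leq w_a(p_a)\leq R$, so (\ref{eq:beardon}) applies to the elements outside $\langle h_a\rangle$. Hence $p_a$ is thick. If $d(p_a,p_b)\leq 2$, then $h_b$ moves $p_a$ by at most $R+4$, which leaves at most $C$ possibilities for $b$. So a ball of radius $r$ contains $p_a$ for at most $Ce^r$ axes, and the bound follows.

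\textit{ii}. Suppose that a lift of $\gamma\in\Sh$ crosses another axis at $z$. Then $z$ is thick by (\ref{eq:beardon}). Every member of $\Sh$ that meets $\gamma$ has a lift $b$ within distance $R$ of $z$, and $h_b$ moves $z$ by at most $3R$. There are at most $C$ such elements.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:trace}]
In view of Proposition \ref{prop:second} and Corollary \ref{cor:second}, only the traces remain to be bounded. Let $(\mu_j)$ be an orthonormal basis of harmonic Beltrami differentials, and define two functions on $X$ by
\[
\beta(z)=\sum_j|\mu_j(z)|^2=\sup_{\|\mu\|=1}|\mu(z)|^2,\qquad Q(z)=\sum_{a:\,w_a(z)\geq 1}w_a(z)^{-2}.
\]
Corollary \ref{cor:second} and unfolding give $\sum_\gamma\ell_\gamma^{-2}\tr B_\gamma\leq C\int_X\beta Q\,dA$.

Let $r(z)$ be the distance from $z$ to the set of thick points. If $w_a(z)\geq 1$ and $p_a$ is the point of $T_a$ nearest to $z$, then $w_a(z)\geq\cosh d(z,p_a)$. Lemma \ref{lem:count} therefore gives $Q(z)\leq Ce^{-r(z)}$.

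On the other hand, $|\mu(z)|^2\leq C\int_{B(z,1)}|\mu|^2dA$ by the mean value inequality in $\HH$. The ball $B(z,1)$ covers each point of $X$ at most $\#\{h\in\Gamma\mid d(z,hz)\leq 2\}$ times. If $p$ is a thick point nearest to $z$, each such $h$ satisfies $d(z,hp)\leq r(z)+2$. Hence $\beta(z)\leq Ce^{r(z)}$.

Thus $\beta Q\leq C$ everywhere, and $\beta\leq C$ at thick points. The remaining points lie in the standard collars of the geodesics shorter than $\epsilon$, each of area at most $4$ \cite[Ch. 4]{Buser}. Finally,
\[
\int_XQ\,dA=\sum_{\gamma\in\Sh}\frac{1}{\ell_\gamma}\int_{\{\sin y\leq\ell_\gamma\}}dy\leq\pi n_R.
\]
Altogether $\int_X\beta Q\,dA\leq Cn_R$.
\end{proof}

\subsection{Isolated geodesics}
\begin{definition}
Let $\rho\geq 1$. The surface $X$ is \textit{$\rho$-sparse} if $n_R\leq\rho$, the members of $\Sh$ are non-separating and of length at least $1/\rho$, and distinct axes are at distance at least $\rho$.
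\end{definition}

Let $v_\gamma$ be the tangent vector such that $\varepsilon_\gamma=\langle\,\cdot\,,v_\gamma\rangle$. The first estimate below can also be read off Riera's formula \cite{Riera}.

\begin{lemma}\label{lem:sparse}
If $X$ is $\rho$-sparse and $\gamma,\gamma'\in\Sh$, then
\[
|\langle v_\gamma,v_{\gamma'}\rangle-\mathbf 1_{\gamma=\gamma'}|^2\leq C\rho e^{-\rho},\qquad B_{\gamma'}(v_\gamma)\leq C\rho e^{-\rho}.
\]
\end{lemma}
\begin{proof}
For an axis $a$, let $e_a$ be the harmonic Beltrami differential on $\HH$ obtained by lifting $e\,d\overline z/dz$ from $\langle h_a\rangle\backslash\HH$. It satisfies $|e_a(z)|\leq C\rho^{1/2}e^{-2d(z,a)}$. The axes are at mutual distance at least $1$, so the sum of $e^{-2d(z,a)}$ over those with $d(z,a)\geq r$ is at most $Ce^{-r}$. Unfolding (\ref{eq:eps}) shows that $v_\gamma=\sum e_a$, the sum running over the lifts of $\gamma$.

Let $b$ be a lift of $\gamma'$, and put $f=v_\gamma-\mathbf 1_{\gamma=\gamma'}e_b$ on $A_{\gamma'}$. For $a\neq b$ we have $d(z,a)\geq\rho-d(z,b)$. Therefore $|f|\leq C\rho^{1/2}\min(1,e^{-\rho}/\sin y)$, and
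\[
\int_{A_{\gamma'}}|f|^2dx\,dy\leq C\rho e^{-\rho}.
\]
The first estimate follows from (\ref{eq:eps}) and the Cauchy-Schwarz inequality. The second follows from Proposition \ref{prop:second}, because $e_b$ does not depend on $x$.
\end{proof}

\section{Short geodesics in large genus}\label{sec:short}
Convergence in law of $n_R$ is not enough for our purposes, since we shall integrate determinants of size $e^{Cn_R}$.

\begin{proposition}\label{prop:moments}
For all $R\geq 1$ and $\alpha>0$, we have $\sup_g\EE\,e^{\alpha n_R}<\infty$.
\end{proposition}

Let $n_{k,q}$ be the number of sets of $k$ disjoint members of $\Sh$ whose complement has $q$ components. Put $M=2g-2$. Then $n_{k,q}=0$ unless $q\leq\min(k+1,M)$.

\begin{lemma}\label{lem:multi}
For $k\geq 1$ and $1\leq q\leq\min(k+1,M)$,
\[
\EE\,n_{k,q}\leq C^k\,\frac{q^{2k}}{k!\,q!}\,\frac{(M-q)!}{(M-1)!}.
\]
\end{lemma}
\begin{proof}
Set $W_m=(4\pi^2)^m(m-1)!/\sqrt m$. By (\ref{eq:MZ}) we have $V_g\geq W_M/C$. We also have $V_{h,n}\leq CW_{2h-2+n}$ for all $(h,n)$, since the inequality $V_{h,n}\leq V_{h+1,n-2}$ reduces this to $n\leq 3$, where (\ref{eq:MZ}) applies.

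Consider an ordered $k$-tuple with $q$ complementary pieces. Orient its curves and number the pieces. Its orbit is determined by the numbers of the pieces on the $2k$ sides of the curves, together with the Euler characteristics $-m_1,\ldots,-m_q$. The $q!$ numberings yield distinct data. By (a) and (b),
\[
\EE\,n_{k,q}\leq C^k\,\frac{q^{2k}}{k!\,q!}\sum_{m_1+\ldots+m_q=M}\frac{W_{m_1}\cdots W_{m_q}}{W_M}.
\]
Now $M\leq q\,m_1\cdots m_q$. Moreover, iterating the elementary inequality $\sum_{j=0}^nj!\,(n-j)!\leq 3\,n!$ gives $\sum\prod_i(m_i-1)!\leq 3^{q-1}(M-q)!$. The lemma follows.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:moments}]
Suppose that $\Sh$ contains $k$ disjoint geodesics, cutting $X$ into $q$ pieces. If $q<2k/3$, then more than $k/3$ edges of the dual graph lie outside a spanning tree. The corresponding geodesics have connected complement. Hence the probability that $\Sh$ contains $k$ disjoint geodesics is at most
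\[
\EE\,n_{\lceil k/3\rceil,1}+\sum_{2k/3\leq q\leq k+1}\EE\,n_{k,q}.
\]
By Lemma \ref{lem:multi} and the inequality $(M-q)!/(M-1)!\leq 1/(q-1)!$, this is at most $C^kk^{-k/3}$. Lemma \ref{lem:count} \textit{ii} now gives $\PP(n_R\geq Ck)\leq C^kk^{-k/3}$. This bound is independent of $g$ and decays faster than any exponential.
\end{proof}

\begin{corollary}\label{cor:sparse}
We have $\lim_{\rho\to\infty}\limsup_{g\to\infty}\PP(X\text{ is not $\rho$-sparse})=0$.
\end{corollary}
\begin{proof}
The event $n_R>\rho$ is controlled by Proposition \ref{prop:moments}, and the event $\sys<1/\rho$ by (c). A separating member of $\Sh$ exists with probability at most $\EE\,n_{1,2}\leq C/g$. If two distinct axes $a,b$ are at distance less than $\rho$, then $h_a$ and $h_b$ do not commute and move a common point by at most $R+2\rho$. This is controlled by (d).
\end{proof}

\section{Degeneracy of the Chern form}\label{sec:deg}
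Fix rational numbers $t>0$ and $t'$, and put
\[
D=\kappa-t\delta_0-t'\delta',\qquad L=2\pi\sqrt t,\qquad R=L+1.
\]
Let $0<\eta<\min(1,L)$. The constants $C$ will not depend on $\eta$.

\begin{construction}\label{cons}
\textit{i}. Choose a smooth function $\chi:[0,\infty)\to[0,1]$, equal to $1$ on $[0,L-\eta]$ and to $0$ on $[L+\eta,\infty)$, with $\int_0^\infty s\chi(s)\,ds=L^2/2$. Define
\[
F(\ell)=-2\pi\int_\ell^\infty\Big(\frac s\ell-1\Big)\chi(s)\,ds.
\]
Then $F\leq 0$, $F$ vanishes on $[L+\eta,\infty)$, and $F(\ell)=-\pi L^2/\ell+O(1)$ as $\ell\to 0$. Moreover
\begin{equation}\label{eq:ode}
0\leq F'(\ell)\leq\frac{\pi L^2}{\ell^2},\qquad F''(\ell)+\frac2\ell F'(\ell)=-\frac{2\pi}{\ell}\chi(\ell).
\end{equation}
\textit{ii}. Put $c_\gamma=1$ if $\gamma$ is non-separating, and $c_\gamma=t'/t$ otherwise. The locally finite sum
\[
\Phi=\sum_{\gamma\text{ simple}}c_\gamma F(\ell_\gamma)
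\]
is invariant under the mapping class group, so it is a smooth function on $\M$.\\
\textit{iii}. Over $\M$ we identify $D$ with $\kappa$ and give it the metric $h=|\cdot|^2e^{-\Phi/\pi}$. Its first Chern form is $\theta/2\pi^2$, where $\theta=\omega+i\ddb\Phi$.
\end{construction}

We call a metric over $\M$ \textit{bounded} if its ratio to a smooth metric over $\Mb$ lies between two positive constants.

\begin{lemma}\label{lem:metric}
The metric $h$ on $D$ is bounded. As a hermitian form,
\begin{equation}\label{eq:theta}
\theta(\mu)=\|\mu\|^2+\sum_{\gamma\in\Sh}c_\gamma\Big(F'(\ell_\gamma)B_\gamma(\mu)-\chi(\ell_\gamma)|\varepsilon_\gamma(\mu)|^2\Big),
\end{equation}
and $\|\theta-\omega\|_1\leq Cn_R\leq Cg$.
\end{lemma}
\begin{proof}
Near a stable curve, (\ref{eq:pinch}) gives $F(\ell_j)=2\pi t\log|q_j|+O(1)$. The other terms of $\Phi$ are bounded, and so is their number, by Lemma \ref{lem:count}. Hence $e^{-\Phi/\pi}$ is comparable to $\prod_j|q_j|^{-2t_j}$, where $t_j$ is $t$ or $t'$ according to the type of the node. This is the first assertion. Formula (\ref{eq:theta}) follows from the chain rule and (\ref{eq:ode}). The last assertion follows from (\ref{eq:ode}), Theorem \ref{thm:trace} and Lemma \ref{lem:count}.
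\end{proof}

On the compact set $U=\{\sys\geq L+\eta\}$ we have $\Phi=0$ and $\theta=\omega$. The contribution of its complement is measured by
\[
\mathcal E_g(\eta)=\int_{\M\setminus U}|\det\theta|\,d\PP.
\]

\begin{theorem}\label{thm:deg}
We have $\limsup_{g\to\infty}\mathcal E_g(\eta)\leq C\sqrt\eta$.
\end{theorem}
\begin{proof}
Let $\sigma$ be the lowest eigenvalue of $\theta$. Since $|1+x|\leq e^{|x|}$, Lemma \ref{lem:metric} gives
\begin{equation}\label{eq:det}
|\det\theta|\leq\min(1,|\sigma|)\,e^{Cn_R}.
\end{equation}

Suppose that $X$ is $\rho$-sparse, with $\rho$ large, and that its shortest geodesic $\gamma$, which is simple, has length less than $L-\eta$. All the coefficients $c_{\gamma'}$ in (\ref{eq:theta}) equal $1$. By Lemma \ref{lem:sparse}, the Gram matrix of the $v_{\gamma'}$, $\gamma'\in\Sh$, differs from the identity by at most $Ce^{-\rho/4}$ in operator norm. Hence $\sum_{\gamma'}|\varepsilon_{\gamma'}(\mu)|^2\leq(1+Ce^{-\rho/4})\|\mu\|^2$. As $F'B_{\gamma'}\geq 0$ and $\chi\leq 1$, we get $\sigma\geq-Ce^{-\rho/4}$. In the other direction, $\chi(\ell_\gamma)=1$ and $F'(\ell_{\gamma'})\leq C\rho^2$, so the same lemma gives
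\[
\theta(v_\gamma)\leq\|v_\gamma\|^2-\|v_\gamma\|^4+C\rho^4e^{-\rho}\leq Ce^{-\rho/4}\|v_\gamma\|^2.
\]
Therefore $|\sigma|\leq Ce^{-\rho/4}$ on these surfaces.

Any other surface outside $U$ fails to be $\rho$-sparse or has systole in $[L-\eta,L+\eta)$. By (\ref{eq:det}), Proposition \ref{prop:moments} and the Cauchy-Schwarz inequality,
\[
\mathcal E_g(\eta)\leq Ce^{-\rho/4}+C\big(\PP(\text{not $\rho$-sparse})+\PP(L-\eta\leq\sys<L+\eta)\big)^{1/2}.
\]
We let $g\to\infty$ and then $\rho\to\infty$, and apply Corollary \ref{cor:sparse} and (c).
\end{proof}

\section{Hilbert-Samuel formulae on $\Mb$}\label{sec:HS}
\begin{proposition}\label{prop:main}
Let $t>0$ and $t'$ be rational, and $D=\kappa-t\delta_0-t'\delta'$. Then $\vol(D)/\kappa^N$ and $D^N/\kappa^N$ both tend to $e^{-\Lambda(t)}$.
\end{proposition}
\begin{proof}
By Lemma \ref{lem:metric}, Corollary \ref{cor:morse} of the appendix applies to $(D,h)$ and $U$. Since $\int_{\M}\omega^N=(2\pi^2)^N\kappa^N$, it reads
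\begin{equation}\label{eq:compare}
\Big|\frac{\vol(D)}{\kappa^N}-\PP(U)\Big|\leq\mathcal E_g(\eta),\qquad\Big|\frac{D^N}{\kappa^N}-\PP(U)\Big|\leq\mathcal E_g(\eta).
\end{equation}
We let $g\to\infty$ and then $\eta\to 0$, and apply Theorem \ref{thm:deg} and (c).
\end{proof}

\begin{proof}[Proof of Theorem A]
The volume does not decrease when an effective class is added, and $\Lambda$ is continuous. So Proposition \ref{prop:main} implies item \textit{ii}, as well as item \textit{i} for every real $t>0$.

For \textit{iii}, let $p_g(z)=(\kappa-z\delta)^N/\kappa^N$. Take $\Phi$ from Construction \ref{cons} with $t=t'=1$ and $\eta=1/2$. For rational $z$, the metric $|\cdot|^2e^{-z\Phi/\pi}$ on $\kappa-z\delta$ is bounded. Corollary \ref{cor:morse} gives
\[
p_g(z)=\EE\det(\omega+z\,i\ddb\Phi).
\]
Both sides are polynomials, so the identity holds for complex $z$. Hence $|p_g(z)|\leq\EE\,e^{C|z|n_R}$, and the $p_g$ are locally uniformly bounded by Proposition \ref{prop:moments}. They converge to $e^{-\Lambda}$ at positive rational points, by Proposition \ref{prop:main}. Vitali's theorem gives \textit{iii}.

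If $-1\leq t\leq 0$, the class $\kappa-t\delta=(1+t)\kappa-12t\lambda$ is nef. Its volume is its self-intersection, so \textit{i} follows from \textit{iii}. If $t<-1$, then $\kappa-t\delta=12\lambda+b\delta$ with $b>0$. A multiple of $\lambda$ is pulled back from the normalized Satake compactification of the moduli of curves. For $g\geq 3$ the morphism to this compactification is birational and contracts every component of $\delta$. Therefore $\vol(12\lambda+b\delta)=\vol(12\lambda)$, and we are back to $t=-1$.
\end{proof}

\begin{proof}[Proof of Theorem B]
For $g\geq 4$, Harris and Mumford \cite{HM} show that pluricanonical forms on the smooth locus of the compactified coarse space extend to a desingularization. They also show that its canonical class pulls back to
\[
13\lambda-2\delta-\delta_1=\frac{13}{12}\Big(\kappa-\frac{11}{13}\delta-\frac{12}{13}\delta_1\Big).
\]
The first equivalent thus follows from Theorem A \textit{ii} and $\kappa^N=N!\,V_g/(2\pi^2)^N$. The second is Theorem A \textit{iii} at $z=-1$, because $\kappa+\delta=12\lambda$.
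\end{proof}

\section{Application to the mass of cusp forms}\label{sec:mass}
Fix a rational number $t>0$, and let $k$ run over sufficiently divisible integers. View $S_k=H^0(\Mb,k(\kappa-t\delta))$ as a subspace of $H^0(\Mb,k\kappa)$, with the scalar product $\int|s|^2d\PP$. Let $d_k$ be its dimension and $b_k=\sum_j|s_j|^2$ its Bergman function, where $(s_j)$ is an orthonormal basis. For large $g$ and $k$, Theorem A gives $d_k>0$, and $b_k/d_k$ is a probability density on $\M$.

\begin{theorem}\label{thm:mass}
With $L=2\pi\sqrt t$, we have
\[
\lim_{g\to\infty}\limsup_{k\to\infty}\int_{\M}\Big|\frac{b_k}{d_k}-e^{\Lambda(t)}\,\mathbf 1_{\{\sys\geq L\}}\Big|\,d\PP=0.
\]
\end{theorem}

We use Berman's local Morse inequality in degree $0$ \cite{Berman}. Consider a line bundle with a smooth metric of Chern form $\vartheta$, and a smooth volume form $\nu$. Then the Bergman function $b'_k$ of its $k$-th power is locally $O(k^N)$, and $\limsup_kN!\,k^{-N}b'_k\,\nu\leq|\vartheta^N|$ pointwise. Both facts come from the mean value inequality on small balls. They therefore hold for any space of square integrable holomorphic sections. They also hold on orbifolds, the second one at points with trivial isotropy.

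\begin{proof}
Use Construction \ref{cons} with $t'=t$. Then $\Phi\leq 0$, and $\Phi$ tends to $-\infty$ at the boundary. Fix a large $g$ and put $v=\vol(D)/\kappa^N>0$, so that $d_k\sim v\kappa^Nk^N/N!$ \cite[Ex. 11.4.7]{Lazarsfeld}. The local inequality on $\M$ and dominated convergence give
\begin{equation}\label{eq:upper}
\int_U(b_k/d_k-1/v)^+\,d\PP\longrightarrow 0.
\end{equation}

Let $h_j$ be the smooth metrics on $D$ given by Proposition \ref{prop:smooth}. They are uniformly comparable to $h$. Hence there is a compact set $\Omega$, with $U\subset\Omega\subset\M$, outside of which $|\cdot|^2\leq h_j/2$ for all $j$. Take $j$ so large that $h_j=h$ on $\Omega$. Then $|\cdot|^2\leq h_j$ on $\Omega$, with equality on $U$. Choose a smooth volume form $\nu$ on $\Mb$ that agrees with $\PP$ on $\Omega$. Let $\|\cdot\|'$ and $b'_k$ be the norm and the Bergman function of $S_k$ for $(h_j,\nu)$. As $b'_k=O(k^N)$ on $\Mb$, every $s\in S_k$ satisfies
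\[
\int|s|^2d\PP\leq\big(1+O(2^{-k}k^N)\big)\|s\|'^{\,2}.
\]
A Bergman function is the supremum of the pointwise square norms of unit vectors. Therefore $b_k\geq(1-o(1))\,b'_k$ on $U$. Both functions have total mass $d_k$, so the local inequality for $h_j$ yields
\[
\limsup_{k\to\infty}\int_{\M\setminus U}\frac{b_k}{d_k}\,d\PP\leq\frac{1}{v\kappa^N}\int_{\Mb\setminus U}|c_1(h_j)^N|.
\]
As $j\to\infty$, the right hand side tends to $\mathcal E_g(\eta)/v$.

Put $f_k=b_k/d_k-\mathbf 1_U/v$. With (\ref{eq:upper}), we have shown that $\limsup_k\int f_k^+d\PP\leq\mathcal E_g(\eta)/v$. By (\ref{eq:compare}), also $|\int f_k\,d\PP|\leq\mathcal E_g(\eta)/v$. Hence $\limsup_k\int|f_k|\,d\PP\leq 3\mathcal E_g(\eta)/v$. We let $g\to\infty$ and then $\eta\to 0$, and conclude by Theorem \ref{thm:deg}, Theorem A and (c).
\end{proof}

\section{Appendix}
In this appendix $g$ is fixed. Let $D$ be a $\QQ$-line bundle on $\Mb$, and $h$ a bounded metric on $D$ that is smooth over $\M$. Suppose that its Chern form $\vartheta$ satisfies $-A\omega\leq\vartheta\leq A\omega$ for some constant $A$. Let $(\Omega_j)$ be an exhaustion of $\M$ by compact sets.

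\begin{proposition}\label{prop:smooth}
There are smooth metrics $h_j$ on $D$ over $\Mb$, comparable to $h$ uniformly in $j$, such that $h_j=h$ near $\Omega_j$ and
\[
\int_{\Mb\setminus\Omega_j}|c_1(h_j)^N|\longrightarrow 0.
\]
\end{proposition}
\begin{proof}
Write $D=D_1-D_2$, with $D_2=m\kappa$ and $m$ large. Both $D_i$ are then ample, and they carry bounded metrics whose Chern forms $\alpha_i$ are positive definite on $\M$. We smooth each of them separately.

Write $\alpha_i=\alpha^0+i\ddb\varphi$, where $\alpha^0$ is a smooth semipositive Chern form of $D_i$ and $\varphi$ is bounded and non-negative. Since $D_i-c\delta$ is ample for small $c>0$, there is a smooth function $\psi\leq 0$ on $\M$ that tends to $-\infty$ at the boundary and satisfies $\alpha^0+i\ddb\psi\geq 0$. Let $\xi$ be a smooth function with values in $[0,1]$, equal to $0$ near $\Omega_j$ and to $1$ near the boundary. Put
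\[
\varphi'=(1-s\xi)\varphi+s\xi\psi.
\]
For small $s>0$ we have $\alpha^0+i\ddb\varphi'\geq 0$. This holds by convexity near the boundary, and by the definiteness of $\alpha_i$ on the remaining compact set.

Fix a smooth convex function $G$, constant on $(-\infty,-1]$, with $G(x)=x$ for $x\geq 0$. The function $G(\varphi')$ is smooth on $\Mb$, bounded independently of $j$, and equal to $\varphi$ near $\Omega_j$. As $0\leq G'\leq 1$, the form $\alpha_{i,j}=\alpha^0+i\ddb G(\varphi')$ is semipositive.

Let $h_j$ be the quotient of the two metrics so obtained. Pointwise, $|c_1(h_j)^N|\leq(\alpha_{1,j}+\alpha_{2,j})^N$. Hence
\[
\int_{\Mb\setminus\Omega_j}|c_1(h_j)^N|\leq(D_1+D_2)^N-\int_{\Omega_j}(\alpha_1+\alpha_2)^N.
\]
The local potentials of $\alpha_1+\alpha_2$ are bounded, so they extend plurisubharmonically across the boundary. By Bedford-Taylor \cite{BT}, their Monge-Amp\`ere measure has total mass $(D_1+D_2)^N$ and does not charge the boundary. The right hand side therefore tends to $0$.
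\end{proof}

\begin{corollary}\label{cor:morse}
We have $D^N=\int_{\M}\vartheta^N$. If $\vartheta$ is positive definite on a compact set $U\subset\M$, then
\[
\Big|\vol(D)-\int_U\vartheta^N\Big|\leq\int_{\M\setminus U}|\vartheta^N|.
\]
\end{corollary}
\begin{proof}
By Proposition \ref{prop:smooth}, it is enough to treat a metric that is smooth over $\Mb$. The first assertion is then clear. Let $Z\to\Mb$ be a finite surjective morphism from a projective manifold \cite{Looijenga}. Pull-back multiplies the volume and the integrals by the same degree, so we may work on $Z$. Let $Z(q)$ be the set where $\vartheta$ is non-degenerate with $q$ negative eigenvalues. Demailly's inequalities \cite{Demailly} state that
\[
\int_{Z(0)\cup Z(1)}\vartheta^N\leq\vol(D)\leq\int_{Z(0)}\vartheta^N.
\]
The preimage of $U$ lies in $Z(0)$, and the second assertion follows.
\end{proof}

\end{document}
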